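\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Message Passing Matches Every Low-Degree Decoder\\ on Every Signal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A vector $\beta\in\R^p$ is to be estimated from $n$ measurements $y=X\beta+\sigma w$, where $X$ and $w$ are Gaussian. Approximate message passing (AMP) turns this task into a sequence of denoising problems, and it is tuned by minimizing the denoising risk at each iteration. Two questions remain. (i) Can an efficient algorithm of a different kind beat message passing with well chosen denoisers? (ii) Does the answer depend on the structure of $\beta$?

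We answer both questions negatively for decoders that are polynomials in $(X,y)$ of degree $D=o(\sqrt n)$. There is no prior, no structural assumption on $\beta$, and no restriction on $p$. From any such decoder we construct a denoiser, computable in time $\exp(O(D^2+D\log np))$, whose error at noise level $\tau$ is at most
\[
\max\{R(\beta),\ \tau^2-\sigma^2\}+\eps
\]
for every signal of bounded energy. Here $\eps>0$ is arbitrary and $R(\beta)$ is the risk of the decoder at $\beta$, maximized over noise variances in $[\sigma^2,\sigma^2+\eps]$. It follows that a constant number of message passing iterations with $(1+\eps)n$ measurements match the decoder, up to $\eps$, on all these signals at once. It also follows that, on any class of such signals, the state evolution of the minimax denoiser is a lower bound for all these decoders.
\end{abstract}

\section{Introduction}

\subsection{Motivation}
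Suppose that a signal $\beta\in\R^p$ is observed through
\begin{equation}\label{eq:model}
y=X\beta+\sigma w,
\end{equation}
where $X\in\R^{n\times p}$ has iid $N(0,1/n)$ entries and $w\sim N(0,I_n)$ is independent of $X$. Given denoisers $\eta_t:\R^p\to\R^p$, the AMP algorithm \cite{DMM} iterates
\begin{equation}\label{eq:amp}
\beta^{t+1}=\eta_t(\beta^t+X^\top z^t),\qquad
z^t=y-X\beta^t+\frac{\operatorname{div}\eta_{t-1}}{n}\,z^{t-1}.
\end{equation}
The input of $\eta_t$ behaves like $\beta$ plus white Gaussian noise \cite{BM,BMN}. Mousavi, Maleki and Baraniuk \cite{MMB} used this fact to tune soft thresholding. They showed that minimizing the denoising risk at each step is optimal among all threshold sequences, that this can be done from the data, and that the result has the risk of the best LASSO. Metzler, Maleki and Baraniuk \cite{DAMP} carried the method over to general denoisers. Donoho, Johnstone and Montanari \cite{DJM} found, for many signal classes, that the number of measurements it needs is the minimax risk of the denoiser.

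These results say that a good denoiser gives a good decoder. Whether choosing the denoiser is all that matters depends on the converse. Without a limit on computation the converse is false, since exhaustive search recovers discrete signals from far fewer measurements than AMP needs. For polynomial time algorithms and signals with iid coordinates it is a well known conjecture; see \cite[Conjecture 1.1]{CM}. For the signals that motivate general denoisers, such as images or outputs of generative models, there is not even a tractable prior to analyze.

In this paper we prove the converse for low-degree polynomials, a standard proxy for efficient algorithms \cite{SW,Wein}. The proof converts the decoder into a denoiser, and the conversion is valid for each signal separately.

\subsection{Related work on the optimality of AMP}
Earlier comparisons of AMP with other algorithms are of three kinds.
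\begin{enumerate}[(i)]
\item \emph{Convex programs.} The phase transition of a convex penalty equals the minimax risk of its proximal map \cite{ALMT,OH}. For iid priors, Celentano and Montanari \cite{CM} showed under a mild condition that no convex penalty beats Bayes AMP. In these results the algorithm comes with a denoiser, namely the proximal map.

\item \emph{First order methods.} For iid priors, Bayes AMP is optimal among algorithms that use a bounded number of multiplications by $X$ and $X^\top$ \cite{CMW,MWu}. Here the competitor is assumed to access $X$ in the way that AMP does.

\item \emph{Low-degree polynomials.} This is the closest work. For rank-one matrix estimation with an iid prior, Montanari and Wein \cite{MW} proved that polynomials of constant degree cannot beat Bayes AMP. Li \cite{Li} treated growing degree, and Fu, Jones, Sohn and Wein \cite{FJSW} reached degree $o(n)$. For the linear model, \cite{FP,AV} prove low-degree lower bounds for detection under particular sparse priors. Each of these results depends on the form of the prior. Ours hold for every signal, hence for every prior, and they also apply when denoising is itself computationally hard. In exchange, our range of degrees is $o(\sqrt n)$, and the decoder must tolerate a small error in the noise variance.
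\end{enumerate}

We use several known ideas. Lemma \ref{lem:var} is a variance bound of Bhattacharyya's type \cite{Bh}. Rounding a tensor by Gaussian contractions comes from work on tensor decomposition \cite{BKS,MSS}. The last step of our denoiser uses Gaussian smoothing as in \cite{CRK} and the splitting of a Gaussian observation as in \cite{OLT}. Proposition \ref{prop:se} uses Bolthausen's conditioning \cite{Bo,BM} in an orthogonalized form, as in \cite{MWu}. The main new steps are Lemmas \ref{lem:split} and \ref{lem:round}.

\section{Framework}

\subsection{Notation}
We write $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor, and $\Phi$ for the standard normal distribution function. The letters $Z,Z',Z_j$ denote independent standard Gaussian vectors in $\R^p$. We fix $K\ge1$ and $\eps\in(0,1)$, assume $0\le\sigma^2\le K$, and set
\[
\cB=\{\beta\in\R^p:|\beta|^2\le Kn\},\qquad L(\hat\beta,\beta)=|\hat\beta-\beta|^2/n .
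\]
Constants $C$ depend only on $K$ and $\eps$ and may change from line to line. In particular they do not depend on $p$.

It is often convenient to put $b=\beta/\sqrt n$ and $W=\sqrt n X$. Then $y=Wb+\sigma w$, $|b|^2\le K$, the loss is $|\hat b-b|^2$, and the observation $\beta+\tau Z$ becomes $b+\tau Z/\sqrt n$. We use the same symbol for an estimator and its rescaled version.

\subsection{Polynomial decoders}
\begin{definition}\label{def:risk}
A decoder of degree $D\ge1$ is a map $G(X,y)\in\R^p$ whose coordinates are polynomials of total degree at most $D$ in the entries of $X$ and $y$. Its risk is
\[
R_G(\beta,\sigma)=\max_{\sigma^2\le s\le\sigma^2+\eps}\E\,L\big(G(X,X\beta+\sqrt s\,w),\beta\big).
\]
For a finite family $\cG$ of decoders, $R_\cG(\beta,\sigma)=\min_{G\in\cG}R_G(\beta,\sigma)$.
\end{definition}
The coefficients are arbitrary, so they may encode any knowledge of a prior or a signal class. The maximum over $s$ means that the noise variance is known only up to $\eps$. The risk can only decrease when $\eps$ decreases. One may think of $\cG$ as a grid of tuning parameters, and of $R_\cG$ as the risk of an oracle that tunes with knowledge of $\beta$.

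\subsection{Denoisers and state evolution}
A \emph{denoiser} is a measurable, possibly randomized, map $\eta:\R^p\to\R^p$. For regular denoisers, the noise level $\tau_t$ at iteration $t$ of \eqref{eq:amp} follows the \emph{state evolution} \cite{BM,BMN}
\begin{equation}\label{eq:se}
\tau_{t+1}^2=\sigma^2+\E\,L\big(\eta_t(\beta+\tau_tZ),\beta\big).
\end{equation}
Thus AMP makes progress at level $\tau$ when its denoiser has risk below $\tau^2-\sigma^2$. We use \eqref{eq:se} only to interpret the results.

\section{Main contributions}

\subsection{From decoders to denoisers}
Our first question is whether a decoder of error $R$ contains denoisers that let \eqref{eq:se} descend to $\sigma^2+R$. Up to an arbitrarily small slack, it does.

\begin{theorem}\label{thm:main}
Let $\cG$ be a finite family of decoders of degree $D$, let $0<\tau^2\le3K$ and $\alpha\in(0,1/2)$, and suppose that
\[
n\ge C\big(D^2+\log|\cG|+\log(1/\alpha)\big).
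\]
There is a denoiser $\eta$ such that for every $\beta\in\cB$ and every $\sigma^2\le K$, with probability at least $1-\alpha$,
\begin{equation}\label{eq:main}
L\big(\eta(\beta+\tau Z),\beta\big)\le\max\{R_\cG(\beta,\sigma),\ \tau^2-\sigma^2\}+\eps .
\end{equation}
Given the coefficients of the decoders, $\eta$ can be evaluated with $(|\cG|/\alpha)^Ce^{CD^2}(np)^{CD}$ arithmetic operations and random draws.
\end{theorem}

The proof is in Section \ref{sec:pfmain}. The denoiser depends on neither $\beta$ nor $\sigma$. For one decoder and fixed $\alpha$, its running time is polynomial when $D$ is constant and quasi-polynomial when $D$ is polylogarithmic.

\subsection{Message passing matches every decoder}\label{sec:alg}
Our second question is whether these denoisers can be used to recover $\beta$. They need not be continuous, so the divergence in \eqref{eq:amp} is unavailable. We replace it by orthogonalization.

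The algorithm takes a number of iterations $T$, noise levels $\tau_0,\dots,\tau_{T-1}$, denoisers $\eta_0,\dots,\eta_{T-1}$, and a number $\eps_1\in(0,1)$. It uses at most $(1+\eps)n$ measurements, each distributed like a row of \eqref{eq:model}. It first adds independent $N(0,\eps_1)$ noise to each of them. It keeps $N=\lceil(1+\eps/2)n\rceil$ rows, again called $(W,y)$, and sets aside $T$ further blocks of $\lfloor\eps n/(4T)\rfloor$ rows each.

The algorithm builds orthonormal vectors $v_1,v_2,\dots\in\R^p$ and $q_0,q_1,\dots\in\R^N$. Let $P_t$ be the projection onto $\operatorname{span}(v_1,\dots,v_t)$ and $P_t^\perp=I-P_t$. Start with $\hat b_0=0$, $\rho_0=|y|$, $q_0=y/\rho_0$ and $\hat a_0=-1$. For $t=0,\dots,T-1$ do the following, with fresh Gaussian vectors each time.
\begin{enumerate}[(i)]
\item Multiply by $W^\top$:
\[
\hat\mu_t=\frac{-\hat a_t\rho_t}{\max\{\eps_1,\ |y|^2/N-|\hat b_t|^2\}},\qquad
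g_t=P_t^\perp W^\top q_t+P_tZ+\hat\mu_t\hat b_t .
\]
\item Let $\Gamma=n/\tau_t^2$. For $j=0,\dots,t$ in turn, let $\lambda_j$ be the largest number in $[0,1]$ with $\sum_{i\le j}\lambda_i\hat\mu_i^2\le\Gamma$. Set
\[
u^t=\Gamma^{-1}\sum_{j\le t}\hat\mu_j\Big(\lambda_jg_j+\sqrt{\lambda_j(1-\lambda_j)}\,Z_j\Big).
\]
\item Denoise, and choose $v_{t+1}$ so that $\eta_t(u^t)\in\operatorname{span}(v_1,\dots,v_{t+1})$.
\item Multiply by $W$: let $\rho_{t+1}q_{t+1}$, with $\rho_{t+1}>0$, be the component of $Wv_{t+1}$ orthogonal to $q_0,\dots,q_t$.
\item Let $\hat a_{t+1}$ be the average of $y_a\ip{W_a}{v_{t+1}}$ over the rows $a$ of the next unused block, clipped to $[-\sqrt K,\sqrt K]$. Set $\hat b_{t+1}=\hat b_t+\hat a_{t+1}v_{t+1}$.
\end{enumerate}
The output is $\hat\beta=\sqrt n\,\hat b_T$. We assume $p\ge T$. Otherwise step (v), applied to the standard basis, already has risk $O(1/n)$.

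The next result is a one-sided form of \eqref{eq:se} for arbitrary denoisers and arbitrary $p$.

\begin{proposition}\label{prop:se}
Let $\beta\in\cB$ and $\sigma_t^2=\sigma^2+\eps_1+|P_t^\perp b|^2$. There is $C'=C'(K,\eps,T,\eps_1)$ such that the following hold for $n\ge C'$. First, $\E|\hat b_T-P_Tb|^2\le C'/n$. Second, if $0<\tau_t^2\le3K$ and $\bP\big(L(\eta_t(\beta+\tau_tZ),\beta)>m\big)\le\alpha<1$, then
\[
\bP\Big(\sigma_t^2\le(1+\eps/4)\tau_t^2\ \text{ and }\ |P_{t+1}^\perp b|^2>m\Big)\le\frac{C'}{\log(1/\alpha)}+\frac{C'}{\sqrt n}.
\]
\end{proposition}

\begin{theorem}\label{thm:complete}
Let $\cG$ be a finite family of decoders of degree $D$, and let $n\ge C(D^2+\log|\cG|)$. There are $T$, $\eps_1$ and $(\tau_t)$, depending only on $K$ and $\eps$, such that the algorithm above, run with denoisers from Theorem \ref{thm:main}, satisfies
\[
\E\,L(\hat\beta,\beta)\le R_\cG(\beta,\sigma)+\eps\qquad\text{for all }\beta\in\cB\text{ and all }\sigma^2\le K .
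\]
\end{theorem}

The proofs are in Sections \ref{sec:pfse} and \ref{sec:pfcomplete}. A polynomial may combine the entries of $X$ in any way. By Theorem \ref{thm:complete}, a constant number of matrix-vector products do as well. The algorithm also matches oracle tuning over exponentially many decoders, and it does not need $\sigma$.

\subsection{Connection to minimax and Bayes denoising}
Theorem \ref{thm:main} turns any lower bound for denoising into a lower bound for polynomial decoders.

\begin{corollary}\label{cor:lower}
Fix $K,\eps,\sigma$. Let $p=p(n)$ be arbitrary and let $G_n$ be decoders of degree $o(\sqrt n)$.
\begin{enumerate}[(a)]
\item For any nonempty sets $\mathcal S_n\subset\cB$, define
\[
M(\tau^2)=\liminf_{n\to\infty}\ \inf_\eta\sup_{\beta\in\mathcal S_n}\E\,L\big(\eta(\beta+\tau Z),\beta\big),
\]
and let $\tau_*^2$ be the supremum of $\{\sigma^2\}\cup\{\tau^2:\sigma^2+M(\tau^2)>\tau^2\}$. Then
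\[
\liminf_{n\to\infty}\ \sup_{\beta\in\mathcal S_n}R_{G_n}(\beta,\sigma)\ge\tau_*^2-\sigma^2 .
\]
\item Let $\beta\sim\pi_n$, where $\pi_n(\cB)\to1$. Suppose that $\tau>0$, that $m>\tau^2-\sigma^2$, and that every sequence of denoisers has $\bP(L(\eta(\beta+\tau Z),\beta)\le m)\to0$. Then $\pi_n(R_{G_n}(\beta,\sigma)\le m')\to0$ for every $m'<m$.
\end{enumerate}
\end{corollary}

The proof is in Section \ref{sec:pfcor}. If $M$ is continuous, $\tau_*^2$ is the largest fixed point of $\tau^2\mapsto\sigma^2+M(\tau^2)$, unless this curve touches the diagonal at a larger point without crossing it. So the bound in (a) is the error that \eqref{eq:se} predicts for AMP with the minimax denoiser. We give three applications.

\paragraph{The formula of Donoho, Johnstone and Montanari.} Take any signal class, for instance low-rank matrices or piecewise constant vectors. Let $\mathfrak M_n$ be the minimax value of $\E|\eta(\beta+Z)-\beta|^2$ over its members in $\cB$. If $\limsup n/\mathfrak M_n<1$, then $M(1)>1$. Part (a) with $\sigma=0$ shows that the worst case risk of $G_n$ is at least $1-o(1)$, however small the fixed $\eps$ is. Hence stable recovery by polynomials of degree $o(\sqrt n)$ requires $n\ge(1-o(1))\mathfrak M_n$. This is a converse to the prediction of \cite{DJM}.

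\paragraph{Correlated designs.} Suppose that the design is $X\Sigma^{1/2}$ for an arbitrary covariance $\Sigma$. Then $\Sigma^{1/2}G(X\Sigma^{1/2},y)$ is a decoder of the same degree for the signal $\Sigma^{1/2}\beta$. Corollary \ref{cor:lower} therefore bounds the prediction error of $G$ by the state evolution of the model $\Sigma^{1/2}\beta+\tau Z$, with no condition on $\Sigma$.

\paragraph{Classes that are hard to denoise.} The running time in Theorem \ref{thm:main} transfers computational barriers too. Let $\beta=\sqrt n\,x^{\otimes3}$ for a unit vector $x\in\R^d$, and let $n=d^{3/2-c}$ with $0<c<1/2$. Suppose that a decoder of polylogarithmic degree has $R_G(\beta,0)\le1/2$ for all $x$. Taking $\tau^2=1/2$, its coefficients give a quasi-polynomial time algorithm that estimates $x^{\otimes3}$ from $\sqrt{2n}\,x^{\otimes3}+Z$ with squared error $1/2+\eps$. This would solve tensor PCA \cite{MR} a polynomial factor below its conjectured threshold $d^{3/4}$.

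\section{Proofs of the main results}

\subsection{Background}
Let $F$ be a polynomial on a Euclidean space. Let $\Lambda$ be a quadratic form on that space, identified with a self-adjoint operator and \emph{not necessarily positive}. Define
\[
\cN_\Lambda[F](x)=\sum_{l\ge0}\frac1{l!}\ip{\nabla^lF(x)}{\Lambda^{\otimes l}\nabla^lF(x)} .
\]
For vector-valued $F$ we sum over coordinates. If $\zeta$ is a centered Gaussian vector with covariance form $\Omega$, write $\cH_\Omega F(x)=\E F(x+\zeta)$. The operator $\cH_\Omega-I$ lowers the degree, so $\cH_\Omega$ is a bijection on polynomials of degree at most any given bound. It fixes constants.

\begin{lemma}\label{lem:N}
(a) If $0\preceq\Lambda\preceq\Lambda'$, then $\cN_\Lambda[F]\le\cN_{\Lambda'}[F]$.
(b) For every $\Lambda$, $\ \E\,\cN_\Lambda[F](x+\zeta)=\cN_{\Lambda+\Omega}[\cH_\Omega F](x)$.
\end{lemma}
\begin{proof}
Part (a) holds because $\Lambda^{\otimes l}\preceq(\Lambda')^{\otimes l}$. For (b), note that $\cN_\Lambda[F](x)$ is $e^{\Lambda(\nabla_1,\nabla_2)}F(x_1)F(x_2)$ evaluated at $x_1=x_2=x$. Averaging over $\zeta$ applies the operator
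\[
e^{\Omega(\nabla_1+\nabla_2,\nabla_1+\nabla_2)/2}=e^{\Omega(\nabla_1,\nabla_2)}\,e^{\Omega(\nabla_1,\nabla_1)/2}\,e^{\Omega(\nabla_2,\nabla_2)/2}.
\]
The last two factors apply $\cH_\Omega$ to each copy of $F$. All the series are finite.
\end{proof}

\begin{lemma}\label{lem:PZ}
Let $x$ be a vector of polynomials of degree at most $d$ in jointly Gaussian variables. If $|Y|\le|x|^2$ and $\E Y\ge\gamma\,\E|x|^2>0$, then $\bP(Y>0)\ge\gamma^29^{-d}$.
\end{lemma}
\begin{proof}
Gaussian hypercontractivity \cite[Chapter 5]{Ja} gives $\E x_i^4\le9^d(\E x_i^2)^2$. Hence $\E|x|^4\le9^d(\E|x|^2)^2$. Now use $(\E Y)^2\le\bP(Y>0)\,\E Y^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:pfmain}

\subsubsection{Roadmap of the proof}
For $b\in\R^p$ and $v\in\R$ let
\[
\Sigma(b,v)=\begin{pmatrix}I_p&b\\ b^\top&v\end{pmatrix}.
\]
At noise variance $s$, the rows of $(W,y)$ are iid $N(0,\Sigma(b,|b|^2+s))$. The proof has four steps.
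\begin{enumerate}
\item We regard the mean of a decoder as a polynomial in the whole covariance matrix, and bound the risk from below by its derivatives.
\item We split this bound into the risk of a denoiser and a sum of terms $\E\ip U{S^{\otimes k}U}$. The tensors $U$ can be computed from the noisy signal. The matrix $S$ is the row covariance at the formal noise variance $-r$, where $r\approx\tau^2-\sigma^2$.
\item If these terms are nonnegative, the denoiser is as good as the decoder. If one is negative, we show that $U$ can be rounded to a point within squared distance about $r$ of $b$.
\item This succeeds only with probability $e^{-CD^2}$. We repeat it and select a good output from the data.
\end{enumerate}

\subsubsection{A variance bound}
Let $\mathbb S$ be the space of symmetric $(p+1)\times(p+1)$ matrices with the trace inner product. We view $\mathbb S^{\otimes l}$ as a subspace of $(\R^{p+1})^{\otimes2l}$. Put $n'=n+D$.

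\begin{lemma}\label{lem:var}
Let $f$ be a polynomial of degree at most $D$ in a matrix with $n$ iid $N(0,\Sigma)$ rows. Then $\varphi(\Sigma)=\E f$ is a polynomial on $\mathbb S$ of degree at most $D/2$, and for $\Sigma\succ0$,
\[
\E f^2\ge\sum_{l\ge0}\frac{(2/n')^l}{l!}\ip{\nabla^l\varphi(\Sigma)}{\Sigma^{\otimes2l}\nabla^l\varphi(\Sigma)} .
\]
\end{lemma}
\begin{proof}
The first claim follows from Wick's formula. For the second, a linear change of variables in each row reduces us to $\Sigma=I$. Let $F_j=\E\nabla^jf$, a symmetric tensor of order $j$ over $\R^n\otimes\R^{p+1}$. Lemma \ref{lem:N}(b) with $\Lambda=0$ gives $\E f^2=\sum_j|F_j|^2/j!$. If $\nabla_a$ is the gradient in row $a$, then
\[
\varphi(I+H)=\E\Big[\exp\Big(\tfrac12\sum_a\nabla_a^\top H\nabla_a\Big)f\Big].
\]
Fix $l\le D/2$, and let $A=\nabla^l\varphi(I)$ and $J=I_n^{\otimes l}\in(\R^n)^{\otimes2l}$. Regard $J\otimes A$ as a tensor of order $2l$ over $\R^n\otimes\R^{p+1}$. The last display gives
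\[
|A|^2=2^{-l}\ip{F_{2l}}{J\otimes A}\le2^{-l}|F_{2l}|\,|\operatorname{Sym}(J\otimes A)|,
\]
where $\operatorname{Sym}$ averages over the permutations $\pi$ of the $2l$ positions. Since $\ip J{\pi J}\ge0$,
\[
|\operatorname{Sym}(J\otimes A)|^2=\frac1{(2l)!}\sum_\pi\ip J{\pi J}\ip A{\pi A}\le|A|^2\ip J{\operatorname{Sym}J}.
\]
For $g\sim N(0,I_n)$, Wick's formula says $\E g^{\otimes2l}=(2l-1)!!\operatorname{Sym}J$. Therefore
\[
\ip J{\operatorname{Sym}J}=\frac{\E|g|^{2l}}{(2l-1)!!}=\frac{n(n+2)\cdots(n+2l-2)}{(2l-1)!!}\le\frac{(n')^l}{(2l-1)!!}.
\]
Using $(2l)!=2^l\,l!\,(2l-1)!!$, we get $|F_{2l}|^2/(2l)!\ge(2/n')^l|A|^2/l!$. Sum over $l$.
\end{proof}

\subsubsection{Splitting the risk}

\begin{lemma}\label{lem:split}
Let $G$ have degree $D$, let $0<\theta^2\le4K$, and let $n\ge CD$. There are a constant $\kappa=\kappa(K,\eps)$ and a polynomial map $\psi:\mathbb S\to\R^p$ of degree at most $D/2$ with the following property. Let $\beta\in\cB$, $\sigma^2\le K$, and
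\begin{equation}\label{eq:v}
v-|b|^2-\sigma^2\in[\eps/2,\,3\eps/4].
\end{equation}
Put $u=b+\theta Z/\sqrt n$ and $\hat\Sigma=\Sigma(u,\,v+\sqrt{2\kappa/n'}\,\xi)$, where $\xi\sim N(0,1)$ is independent of $Z$. Then for some $r\in[-2K,\theta^2-\sigma^2]$ and $S=\Sigma(b,|b|^2-r)$,
\begin{equation}\label{eq:split}
R_G(\beta,\sigma)\ge\E|\psi(\hat\Sigma)-b|^2+\sum_{1\le l\le D/2}\frac{(2/n')^l}{l!}\sum_{i=1}^p\E\ip{\nabla^l\psi_i(\hat\Sigma)}{S^{\otimes2l}\nabla^l\psi_i(\hat\Sigma)} .
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step i: two quadratic forms.} For $H\in\mathbb S$, let $(h,h_0)\in\R^p\times\R$ be its last column. Let $B=(I_p\ \ b)$. The matrix $\Sigma_s=\Sigma(b,|b|^2+s)$ is $B^\top B$ with $s$ added to its last diagonal entry. Hence, for every real $s$,
\begin{equation}\label{eq:Q}
Q_s(H):=\operatorname{tr}(H\Sigma_sH\Sigma_s)=|BHB^\top|^2+2s|h+h_0b|^2+s^2h_0^2 .
\end{equation}
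The operator of $Q_s$ is the restriction of $\Sigma_s\otimes\Sigma_s$ to $\mathbb S$. Set
\[
s_0=\sigma^2+\eps/4,\qquad\omega=\theta^2n'/n,\qquad r=\omega-\sigma^2-\eps/8 .
\]
For $n\ge CD$ we have $\omega\le\theta^2+\eps/8$, so $r$ is in the stated range. By \eqref{eq:Q},
\begin{align*}
Q_{-r}+2\omega|h|^2&\ge2\omega|h|^2-2r|h+h_0b|^2,\\
Q_{s_0}-Q_{-r}-2\omega|h|^2&=2(s_0+r)|h+h_0b|^2-2\omega|h|^2+(s_0^2-r^2)h_0^2 .
\end{align*}
On each right side the coefficient of $|h|^2$ is at least $\eps/4$, and the other terms are bounded by $C(|h||h_0|+h_0^2)$. So both are at least $-\kappa h_0^2$ for some $\kappa=\kappa(K,\eps)>0$. Define
\[
\Omega_1(H)=\frac{4\kappa}{n'}h_0^2,\qquad\Omega_2(H)=\frac{4\theta^2}n|h|^2+\frac{2\kappa}{n'}h_0^2 .
\]
We have shown that
\begin{equation}\label{eq:order}
0\preceq\tfrac2{n'}Q_{-r}+\Omega_2\preceq\tfrac2{n'}Q_{s_0}+\Omega_1 .
\end{equation}
The forms $\Omega_1,\Omega_2$ do not depend on $b$ or $\sigma$, and $\Omega_2$ is the covariance form of $\hat\Sigma-\Sigma(b,v)$.

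\textbf{Step ii: averaging over the noise variance.} Let $\varphi(\Sigma)$ be the mean of $G/\sqrt n$ when the rows of $(W,y)$ are iid $N(0,\Sigma)$. For $s\in[s_0,\sigma^2+\eps]$ we have $Q_s\succeq Q_{s_0}\succeq0$. Apply Lemma \ref{lem:var} to each coordinate of $G/\sqrt n-b$, treating the subtracted $b$ as a constant, and then use Lemma \ref{lem:N}(a). This gives
\begin{equation}\label{eq:fixeds}
R_G(\beta,\sigma)\ge\cN_{\frac2{n'}Q_{s_0}}[\varphi-b]\big(\Sigma(b,|b|^2+s)\big).
\end{equation}
Let $\xi_D$ follow the Gauss--Hermite quadrature law with $\lfloor D/2\rfloor+1$ nodes. Its first $D$ moments are those of $N(0,1)$. Its nodes are the eigenvalues of the tridiagonal matrix with zero diagonal and off-diagonal entries $\sqrt1,\dots,\sqrt{\lfloor D/2\rfloor}$, so $|\xi_D|\le\sqrt{2D}$.

Take $s=v-|b|^2+\sqrt{4\kappa/n'}\,\xi_D$. By \eqref{eq:v}, this lies in $[s_0,\sigma^2+\eps]$ when $n\ge CD$. The right side of \eqref{eq:fixeds} is a polynomial of degree at most $D$ in $s$. Its average is therefore unchanged if $\xi_D$ is replaced by a standard Gaussian, and Lemma \ref{lem:N}(b) yields
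\[
R_G(\beta,\sigma)\ge\cN_{\frac2{n'}Q_{s_0}+\Omega_1}[\cH_{\Omega_1}\varphi-b]\big(\Sigma(b,v)\big).
\]

\textbf{Step iii: the denoising observation.} Define $\psi=\cH_{\Omega_2}^{-1}\cH_{\Omega_1}\varphi$, which does not depend on $b$, $\sigma$ or $v$. By \eqref{eq:order} and both parts of Lemma \ref{lem:N},
\[
R_G(\beta,\sigma)\ge\cN_{\frac2{n'}Q_{-r}+\Omega_2}[\cH_{\Omega_2}\psi-b]\big(\Sigma(b,v)\big)=\E\,\cN_{\frac2{n'}Q_{-r}}[\psi-b](\hat\Sigma).
\]
Expanding the last expression gives \eqref{eq:split}.
\end{proof}

\subsubsection{Rounding a tensor}
The following procedure takes a tensor $U\in(\R^{p+1})^{\otimes k}$. Let $\delta=\sqrt{\eps/(12k)}$ and start from $c=0\in\R^p$. In one step, choose one of the $k$ positions uniformly at random, and contract $U$ at all other positions with independent standard Gaussian vectors. Call the result $x=(x',x_0)\in\R^p\times\R$, and put $z=x'+x_0c$. If $z\ne0$, replace $c$ by $c\pm\delta z/|z|$ with a random sign. Perform $\lceil K/\delta^2\rceil$ steps, and return one of the visited points, including the first, chosen uniformly.

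\begin{lemma}\label{lem:round}
There is $a=a(K,\eps)\in(0,1)$ with the following property. Let $|b|^2\le K$, $|r|\le4K$ and $S=\Sigma(b,|b|^2-r)$. If
\begin{equation}\label{eq:neg}
\ip U{S^{\otimes k}U}<\tfrac12a^k|U|^2,
\end{equation}
then the output satisfies $|c-b|^2\le\max\{r,0\}+\eps$ with probability at least $e^{-Ck^2}$.
\end{lemma}
\begin{proof}
Suppose that the current point satisfies $\max\{r,0\}+\eps<|b-c|^2\le K$. We show that one step lowers $|b-c|^2$ by at least $\delta^2$ with probability at least $e^{-Ck}$. This proves the lemma, because at most $\lceil K/\delta^2\rceil\le Ck$ consecutive successful steps are needed.

Put $d=b-c$. For any $x=(x',x_0)$ and $z=x'+x_0c$,
\[
x^\top Sx=|z|^2+2x_0\ip dz+(|d|^2-r)x_0^2 .
\]
Define the rank-one matrix $P\succeq0$ by $x^\top Px=(2/\eps)\ip dz^2$, and let $A=S+P$. Since $|d|^2-r\ge\eps$ and $|c|\le2\sqrt K$,
\begin{equation}\label{eq:A}
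x^\top Ax\ge|z|^2+\tfrac\eps2x_0^2\ge a|x|^2
\end{equation}
for some $a=a(K,\eps)\in(0,1)$. The matrix $A_+=A+P$ has its eigenvalues in $[a,C]$, and $A_+-I$ has rank at most $3$.

Consider the polynomial
\[
F(\lambda)=\ip U{(A+\lambda P)^{\otimes k}U}=\sum_jf_j\lambda^j .
\]
Its coefficients are nonnegative, because $A$ and $P$ are positive semidefinite. By \eqref{eq:neg} and \eqref{eq:A}, $F(-1)<f_0/2$. Hence $\sum_{j\ge1}f_j>f_0/2$, and
\[
F'(1)\ge\sum_{j\ge1}f_j>F(1)/3>0 .
\]
Now $F'(1)$ is a sum of $k$ terms, each with $P$ at one position and $A_+$ at the others. Fix a position whose term is at least $F(1)/(3k)$. Let $x$ be the contraction of $U$ at the other positions with independent $N(0,A_+)$ vectors. Then
\[
\E\,x^\top Px\ge\frac{F(1)}{3k},\qquad\E\,x^\top A_+x=F(1).
\]
Apply Lemma \ref{lem:PZ} to $A_+^{1/2}x$ and $Y=x^\top Px-x^\top A_+x/(6k)$. It gives $\bP(Y>0)\ge(6k)^{-2}9^{-k}$.

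The procedure uses $N(0,I)$ vectors instead. Let $\mathcal L$ be the density of $N(0,A_+)^{\otimes(k-1)}$ with respect to $N(0,I)^{\otimes(k-1)}$. At most three eigenvalues of $A_+$ differ from $1$, and they lie in $[a,C]$. So there is $\gamma=\gamma(K,\eps)>0$ with $\E\mathcal L^{1+\gamma}\le C^k$ under the standard Gaussian law. By H\"older's inequality, the event $Y>0$ has probability at least $e^{-Ck}$ under that law too.

On this event, \eqref{eq:A} gives $\ip dz^2>\delta^2|z|^2$. In particular $z\neq0$, and one of the two signs lowers $|d|^2$ by at least $\delta^2$. The right position and sign are chosen with probability at least $1/(2k)$.
\end{proof}

\subsubsection{Construction of the denoiser}
Let $\vartheta^2=\eps/8$ and $\theta^2=\tau^2+2\vartheta^2\le4K$. Fix $\beta$ and $\sigma$ for the analysis, and call $c\in\R^p$ \emph{good} if
\[
|c-b|^2\le\max\{R_\cG(\beta,\sigma),\,\theta^2-\sigma^2\}+\eps/2 .
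\]

\textbf{Step i: a denoiser that sometimes succeeds.} Given $u$, choose $G\in\cG$ and $v\in(\eps/4)\mathbb Z\cap[0,2K+1]$ uniformly, and form $\psi$ and $\hat\Sigma$ as in Lemma \ref{lem:split}. Let $\eta^\circ(u)$ be a uniformly chosen element of the following list: the vector $0$; the vector $\psi(\hat\Sigma)$; and, for each $1\le l\le D/2$, the output of the rounding procedure, with $\eps/2$ in place of $\eps$, applied to
\[
U_l=\sum_{i=1}^p\xi_i\nabla^l\psi_i(\hat\Sigma).
\]
Here the $\xi_i$ are fresh $N(0,1)$ variables. We claim that
\begin{equation}\label{eq:weak}
\bP\big(\eta^\circ(b+\theta Z/\sqrt n)\text{ is good}\big)\ge e^{-\ell},\qquad\ell=CD^2+\log|\cG|\ge1 .
\end{equation}

With probability at least $1/(C|\cG|)$, the chosen $G$ attains $R_\cG$ and $v$ satisfies \eqref{eq:v}. Condition on such a choice. If $R_G>K$, then $0$ is good. So assume $R_G\le K$.

If $\E|\psi(\hat\Sigma)-b|^2\le R_G$, Markov's inequality shows that $\psi(\hat\Sigma)$ is good with probability at least $\eps/(2K+1)$.

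Otherwise, \eqref{eq:split} gives an $l$ with $\E\ip{U_l}{S^{\otimes k}U_l}<0$, where $k=2l\le D$. Let $a$ be the constant of Lemma \ref{lem:round} for $\eps/2$, and put
\[
Y=\frac{\frac12a^k|U_l|^2-\ip{U_l}{S^{\otimes k}U_l}}{(1+\|S\|_{\rm op})^k}.
\]
Then $|Y|\le|U_l|^2$ and $\E Y\ge e^{-CD}\E|U_l|^2>0$. The tensor $U_l$ has degree at most $D$ in Gaussian variables. By Lemma \ref{lem:PZ}, it satisfies \eqref{eq:neg} with probability at least $e^{-CD}$. In that case its rounding is good with probability at least $e^{-CD^2}$, by Lemma \ref{lem:round} and $r\le\theta^2-\sigma^2$. This proves \eqref{eq:weak}.

\textbf{Step ii: repetition.} Given $u=b+\tau Z/\sqrt n$, form
\[
u_1=u+\vartheta Z'/\sqrt n,\qquad u_2=u-(\tau^2/\vartheta)Z'/\sqrt n .
\]
These are independent Gaussian vectors with mean $b$ and covariance at most $CI/n$. Draw candidates $c_j=\eta^\circ(u_1+\vartheta Z_j/\sqrt n)$ for $j=1,\dots,J$, independently given $u_1$, and add $c_0=0$. Let $\chi(u_1)$ be the conditional probability that $c_1$ is good. By \eqref{eq:weak}, $\E\chi(u_1)\ge e^{-\ell}$.

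Unless $\chi\equiv1$, it takes values in $(0,1)$, and the Neyman--Pearson lemma for Gaussian shifts shows that $\Phi^{-1}\circ\chi$ is $(\sqrt n/\vartheta)$-Lipschitz. Thus $\Phi^{-1}(\chi(u_1))$ is a $C$-Lipschitz function of a standard Gaussian vector. Let $\nu$ be its median. Gaussian concentration gives
\[
e^{-\ell}\le\E\chi(u_1)\le\Phi(\nu+Ct)+e^{-t^2/2}\qquad(t>0).
\]
Taking $t^2=2\ell+2$ shows that $\nu\ge-C\sqrt\ell$. By concentration again, with probability at least $1-\alpha/3$,
\[
\chi(u_1)\ge\exp\big(-C(\ell+\log(1/\alpha))\big).
\]
Hence, for $J=\lceil\exp(C(\ell+\log(1/\alpha)))\rceil$ with a larger $C$, some candidate is good with probability at least $1-2\alpha/3$.

\textbf{Step iii: selection.} Let $\eta(u)$ be the candidate nearest to $u_2$. The candidates are independent of $u_2$. So with probability at least $1-\alpha/3$,
\[
|\ip{u_2-b}{c_j-b}|\le\Delta|c_j-b|\quad\text{for all }j,\qquad\Delta^2=C\log(J/\alpha)/n .
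\]
On this event, expanding $|\eta(u)-u_2|^2\le|c_j-u_2|^2$ gives $(|\eta(u)-b|-\Delta)^2\le(|c_j-b|+\Delta)^2$ for every $j$. Since $\min_j|c_j-b|\le\sqrt K$, the assumption on $n$ yields
\[
|\eta(u)-b|^2\le\min_j|c_j-b|^2+\eps/4 .
\]
As $\theta^2=\tau^2+\eps/4$, this proves \eqref{eq:main}.

The construction uses neither $\beta$ nor $\sigma$. Wick's formula and the finite series for $\cH_{\Omega_1}$ and $\cH_{\Omega_2}^{-1}$ give the coefficients of $\psi$ in $(np)^{CD}$ operations. The same bound covers one evaluation of $\eta^\circ$, and there are $J$ evaluations. \qed

\subsection{Proof of Proposition \ref{prop:se}}\label{sec:pfse}
In this proof $C'$ may change from line to line.

\textbf{Step i: conditioning.} Write $y=A\bar b$, where $A$ is $W$ with one more standard Gaussian column and $\bar b=(b,\sqrt{\sigma^2+\eps_1})$. View $\R^p$ as a subspace of $\R^{p+1}$. Let $a_0=-1$, let $a_t=\ip b{v_t}$ for $t\ge1$, and let $d_t=\bar b-P_tb$. Then $|d_t|^2=\sigma_t^2\in[\eps_1,3K]$, and $\sigma_t^2=\sigma_{t-1}^2-a_t^2$ for $t\geq1$.

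The algorithm sees $A$ only through the adaptively chosen products $A\bar b,A^\top q_0,Av_1,A^\top q_1,\dots$. Given any initial segment of these and the auxiliary randomness used so far, the block of $A$ orthogonal to all left and right vectors in the segment is standard Gaussian. This follows by induction from the independence of orthogonal Gaussian projections.

For $t\geq1$, the span of $q_0,\dots,q_{t-1}$ is the image under $A$ of the span of $\bar b,v_1,\dots,v_{t-1}$. The squared distance from $v_t$ to the latter span is $1-a_t^2/\sigma_{t-1}^2$. Therefore
\[
\rho_t^2=(\sigma_t^2/\sigma_{t-1}^2)\,\chi^2_{N-t}\quad(t\ge1),\qquad\rho_0^2=\sigma_0^2\,\chi^2_N ,
\]
where $\chi^2_j$ denotes a chi-squared variable with $j$ degrees of freedom. Also $Ad_t=y-\sum_{j=1}^ta_jAv_j$, so $\ip{q_t}{Ad_t}=-a_t\rho_t$. Put $\mu_t=-a_t\rho_t/\sigma_t^2$. With the convention $\sigma_{-1}^{-2}=0$,
\begin{equation}\label{eq:mu}
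\mu_t^2=(\sigma_t^{-2}-\sigma_{t-1}^{-2})\,\chi^2_{N-t}.
\end{equation}
The component of $A^\top q_t$ along $d_t$ is $\mu_td_t$. Its component orthogonal to $d_t,v_1,\dots,v_t$ is a fresh standard Gaussian. Dropping the last coordinate, we see that given the past, which determines $\hat\mu_t$,
\begin{equation}\label{eq:g}
g_t\sim N\Big(\mu_tP_t^\perp b+\hat\mu_t\hat b_t,\ \ I-\sigma_t^{-2}P_t^\perp bb^\top P_t^\perp\Big).
\end{equation}

\textbf{Step ii: the estimated coefficients.} The block used for $\hat a_t$ is independent of $v_t$. Hence $\hat a_t-a_t$ and $|y|^2/N-\sigma_0^2$ have $L^4$ norm at most $C'/\sqrt n$, while $\rho_t$ has $L^4$ norm at most $C'\sqrt n$. This proves the first claim of the proposition. By Cauchy--Schwarz it also gives
\begin{equation}\label{eq:coef}
\E(\hat\mu_t-\mu_t)^2\le C',\qquad\E\big[\hat\mu_t^2|\hat b_t-P_tb|^2\big]\le C' .
\end{equation}
Summing \eqref{eq:mu}, we get $\E\big|\sum_{j\le t}\hat\mu_j^2-N/\sigma_t^2\big|\le C'\sqrt n$. If $\sigma_t^2\le(1+\eps/4)\tau_t^2$, then $N/\sigma_t^2\ge\Gamma+\eps n/(15K)$. By Markov's inequality,
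\begin{equation}\label{eq:budget}
\bP\Big(\sigma_t^2\le(1+\eps/4)\tau_t^2,\ \ \sum_{j\le t}\hat\mu_j^2<\Gamma\Big)\le C'/\sqrt n .
\end{equation}

\textbf{Step iii: an exactly Gaussian input.} The Kullback--Leibler divergence of \eqref{eq:g} from $N(\hat\mu_tb,I)$ is at most
\[
\tfrac12K(\hat\mu_t-\mu_t)^2+\tfrac12\hat\mu_t^2|\hat b_t-P_tb|^2+\tfrac12\log(3K/\eps_1).
\]
Define a second law $\mathbb Q$ for $(\hat\mu_0,g_0,\dots,\hat\mu_t,g_t)$ as follows. Keep the conditional law of each $\hat\mu_j$ given the preceding terms, and give $g_j$ the conditional law $N(\hat\mu_jb,I)$. By the chain rule, convexity and \eqref{eq:coef}, $\mathrm{KL}(\bP\,\|\,\mathbb Q)\le C'$. Adjoin to both laws the independent randomness of steps (ii) and (iii) of iteration $t$.

Under $\mathbb Q$, the $j$th summand of $\Gamma u^t$ is conditionally $N(\gamma_jb,\gamma_jI)$, where $\gamma_j=\lambda_j\hat\mu_j^2$ is predictable. Append one more such summand with $\gamma_{t+1}=\Gamma-\sum_{j\le t}\gamma_j$. The conditional variances now add up to the constant $\Gamma$. The exponential martingale for the characteristic function shows that the full sum is $N(\Gamma b,\Gamma I)$. The appended summand vanishes when $\sum_{j\le t}\hat\mu_j^2\ge\Gamma$. Therefore the event
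\[
\mathcal E=\Big\{\sum_{j\le t}\hat\mu_j^2\ge\Gamma,\ \ |\eta_t(u^t)-b|^2>m\Big\}
\]
has $\mathbb Q(\mathcal E)\le\alpha$. The data processing inequality gives $\bP(\mathcal E)\le(C'+\log2)/\log(1/\alpha)$. Combine this with \eqref{eq:budget} and $|P_{t+1}^\perp b|\le|\eta_t(u^t)-b|$. \qed

\subsection{Proof of Theorem \ref{thm:complete}}\label{sec:pfcomplete}
Let $\tau_t^2=3K(1+\eps/8)^{-t}$, let $T$ be the least integer with $\tau_T^2\le\eps/4$, and let $\eps_1=\eps\tau_T^2/16$. Let $\eta_t$ be the denoiser of Theorem \ref{thm:main} at level $\tau_t$, with $\eps_1$ in place of $\eps$ and with a small constant $\alpha=\alpha(K,\eps)$. Write $R=R_\cG(\beta,\sigma)$ for the risk with the original $\eps$, which bounds the risk with $\eps_1$.

By Proposition \ref{prop:se}, we can choose $\alpha$ and then $C$ so that, with probability at least $1-\eps/(4K)$, for all $t<T$,
\[
\sigma_t^2\le(1+\eps/4)\tau_t^2\quad\Longrightarrow\quad|P_{t+1}^\perp b|^2\le\max\{R,\tau_t^2-\sigma^2\}+\eps_1 .
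\]
Work on this event. The premise holds at $t=0$. If it holds at $t$, then either $|P_{t+1}^\perp b|^2\le R+\eps_1$, or
\[
\sigma_{t+1}^2\le\tau_t^2+2\eps_1\le(1+\eps/4)\tau_{t+1}^2,
\]
which is the premise at $t+1$. If the first alternative never occurs, then $\sigma_T^2\le\eps/2$. Since $|P_t^\perp b|$ is nonincreasing, in both cases $|P_T^\perp b|^2\le R+\eps/2$. Off the event we still have $|P_T^\perp b|^2\le K$. Hence
\[
\E|\hat b_T-b|^2=\E|P_T^\perp b|^2+\E|\hat b_T-P_Tb|^2\le R+\eps/2+\eps/4+C'/n\le R+\eps .\qed
\]

\subsection{Proof of Corollary \ref{cor:lower}}\label{sec:pfcor}
(a) Let $R$ be the lower limit in the statement, and fix $\tau>0$ with $\sigma^2+M(\tau^2)>\tau^2$. The zero denoiser shows that $M\le K$, so $\tau^2\le2K$. Apply Theorem \ref{thm:main} with accuracy $\eps'<\eps/2$ and $\alpha=\eps'$, and project the denoiser onto $\cB$. This gives
\[
M(\tau^2)\le\max\{R,\tau^2-\sigma^2\}+(1+4K)\eps' .
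\]
Let $\eps'\to0$. Since $M(\tau^2)>\tau^2-\sigma^2$, we must have $R\ge M(\tau^2)>\tau^2-\sigma^2$. Take the supremum over $\tau$.

(b) The zero denoiser shows that $m\le K$, so $\tau^2\le2K$. Choose $\eps'\in(0,\eps]$ with $\max\{m',\tau^2-\sigma^2\}+\eps'\le m$, and apply Theorem \ref{thm:main} with accuracy $\eps'$ and $\alpha=1/4$. The resulting denoiser has loss at most $m$ with probability at least $\frac34\pi_n(\beta\in\cB,\ R_{G_n}(\beta,\sigma)\le m')$. By hypothesis this tends to zero. \qed

\section{Conclusions}
A polynomial decoder of degree $o(\sqrt n)$ for Gaussian measurements can be converted into denoisers that carry message passing to the decoder's own risk. The conversion is valid for every signal of bounded energy. Within this class, designing a recovery algorithm therefore amounts to choosing and tuning denoisers, which is the problem that \cite{MMB} solved for soft thresholding.

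Three questions remain open. First, we expect the results to hold up to degree $o(n)$; only the exponent $k^2$ in Lemma \ref{lem:round} prevents this. Second, we do not know whether the interval of noise variances in Definition \ref{def:risk} can be replaced by a single point. Third, degree is only a proxy for running time, and we make no claim about all polynomial time algorithms.

\end{document}
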